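\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\lay}{\mathrm{lay}}
\newcommand{\nt}{\mathrm{nt}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Sharp convergence rates in homogenization\\ of Stokes systems in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Stokes systems with bounded measurable, rapidly oscillating periodic coefficients in an arbitrary bounded Lipschitz domain. The homogenized tensor is assumed symmetric if $d\ge3$. We prove that the velocity converges in $L^{2d/(d-1)}$ at the rate $O(\e)$, with no logarithmic loss, for forces in $L^{2d/(d+1)}$ and boundary data in $H^1(\partial\Omega)$. No regularity of the homogenized solution is assumed. The first-order expansion has error $O(\e)$ in $H^{1/2}$. For $L^2$ forces, the gradient and the pressure have error $O(\e)$ in $L^2$ weighted by the distance to the boundary. Examples show that the rate, the Lebesgue exponent and the power of the weight are optimal. The proof also covers elliptic systems and Neumann conditions, and so answers a question of Kenig, Lin and Shen.
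\end{abstract}

\section{Introduction and main results}

In periodic homogenization of Stokes systems, the velocity is known to converge in $L^2$ at the rate $O(\e)$ when its limit lies in $H^2$; see S.~Gu \cite{Gu} for smooth domains and Q.~Xu \cite{Xu} for Lipschitz domains and symmetric coefficients. In a Lipschitz domain this regularity can fail even for smooth data, and the rate obtained from the data alone in \cite[Theorem 1.1]{Xu} is $O(\e\ln(1/\e))$. A logarithm also appears for elliptic systems, where C.~Kenig, F.~Lin and Z.~Shen \cite{KLS} left open whether it is necessary. The purpose of this paper is to remove it in both settings.

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain, and let $0<\e\le1$. We consider
\[
(\mathbf{DS}_\e)\qquad
\cL_\e u_\e+\nabla p_\e=F,\quad \dv u_\e=h\quad\text{in }\Omega,\qquad u_\e=g\quad\text{on }\partial\Omega,
\]
where $\cL_\e=-\dv(A(x/\e)\nabla)$. The tensor $A=(a_{ij}^{\alpha\beta})$ is real and measurable, and satisfies
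\begin{gather}
A(y)\xi\cdot\xi\ge\mu|\xi|^2,\qquad |A(y)\xi|\le\mu^{-1}|\xi|\qquad(\xi\in\R^{d\times d}),\label{ell}\\
A(y+z)=A(y)\qquad(z\in\mathbb Z^d),\label{per}
\end{gather}
for some $\mu>0$. The homogenized problem $(\mathbf{DS}_0)$ has the same data and the constant coefficient operator $\cL_0=-\dv(\widehat A\nabla)$. Its solution is $(u_0,p_0)$. Writing $A^*=(a_{ji}^{\beta\alpha})$, we assume that
\begin{equation}\label{sym}
\widehat A=\widehat A^{\,*}\qquad\text{or}\qquad d=2 .
\end{equation}
This holds in particular if $A=A^*$. The data always satisfy $\int_\Omega h=\int_{\partial\Omega}g\cdot n$, where $n$ is the outward unit normal. Put
\[
q=\frac{2d}{d+1},\qquad q'=\frac{2d}{d-1},\qquad
\cD_r=\|F\|_{L^r(\Omega)}+\|h\|_{W^{1,r}(\Omega)}+\|g\|_{H^1(\partial\Omega)},
\]
and define the errors of the first-order expansion by
\begin{equation}\label{wz}
w_\e=u_\e-u_0-\e\chi(\cdot/\e)S_\e(\psi_{2\e}\nabla u_0),\qquad
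z_\e=p_\e-p_0-\pi(\cdot/\e)S_\e(\psi_{2\e}\nabla u_0).
\end{equation}

\begin{thm}[Convergence rates]\label{main}
Assume \eqref{ell}--\eqref{sym}. If $\cD_q<\infty$, then
\begin{equation}\label{main1}
\|u_\e-u_0\|_{L^{\frac{2d}{d-1}}(\Omega)}+\|w_\e\|_{H^{1/2}(\Omega)}\le C\e\,\cD_q .
\end{equation}
If $\cD_2<\infty$, then also
\begin{equation}\label{main2}
\|\nabla w_\e\|_{L^2(\Omega;\delta+\e)}+\inf_{c\in\R}\|z_\e-c\|_{L^2(\Omega;\delta+\e)}\le C\e\,\cD_2 .
\end{equation}
The constant $C$ depends only on $\mu$, $d$ and $\Omega$.
\end{thm}

Here $(\chi,\pi)$ are the correctors, $S_\e$ is a mollifier at scale $\e$, and $\psi_{2\e}$ is a cut-off vanishing near $\partial\Omega$. The function $\delta$ is the distance to $\partial\Omega$, and $\|f\|_{L^2(E;\omega)}^2=\int_E|f|^2\omega$.

Theorem \ref{main} improves \cite[Theorem 1.1]{Xu} in several ways. The bound proved there is $\|u_\e-u_0\|_{L^2}\le C\e\ln(1/\e)\cD_2$ for $A=A^*$ and small $\e$. In \eqref{main1} the logarithm is gone, the norm of the error is stronger, and the norm of the data is weaker. In the plane no symmetry is needed. The $O(\e)$ estimates in $L^{q'}$ of \cite{Sh2,Xu} assume $u_0\in H^2(\Omega)$. The one in \cite{Xu} follows from \eqref{main1}, because replacing $F$ by $\cL_0u_0$ changes only the pressures. Finally, \eqref{main2} contains the $O(\e^{1/2})$ pressure estimate of \cite{Xu} and raises it to $O(\e)$ on compact subsets of $\Omega$.

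As in \cite{Sh2,Xu1,Xu}, we use the duality method of T.~Suslina \cite{Su} and expand the adjoint solution as well. Three tools then remove the logarithm. The first is an expansion of the duality pairing on each period cell. It shows that, up to $O(\e)$, the pairing is $\e$ times a \emph{constant coefficient} bilinear integral. Estimating this integral by absolute values loses a logarithmic factor. The second tool, which uses its cancellation, is a version of B.~Dahlberg's bilinear estimate \cite{Da}. Other versions are in \cite{Ho,Sh1,XZZ}; we prove the one we need by writing $(\mathbf{DS}_0)$ as a first-order system. The third is a non-tangential estimate for the adjoint problem with a force in the dual of $H^{1/2}(\Omega)$, which we obtain from the exterior of $\Omega$.

We also need $L^2(\partial\Omega)$ estimates for $(\nabla u_0,p_0)$. For $\cL_0=-\Delta$ they are due to E.~Fabes, C.~Kenig and G.~Verchota \cite{FKV}. For a general $\widehat A$ the pressure is not harmonic, so we include a proof. It applies a Rellich identity to a vertical primitive of the solution, an idea taken from J.~Pipher and G.~Verchota \cite{PV}.

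The next theorem shows that Theorem \ref{main} is optimal.

\begin{thm}[Sharpness]\label{sharp}
Let $d\ge2$, $\Omega=(0,1)^d$, $A(y)\xi=(2+\sin2\pi y_1)\xi$, and let $1/\e$ be a large integer. There is $c>0$, independent of $\e$, with the following properties.
\begin{itemize}
\item[(i)] For $F=0$, $h=0$, $g=x_1e_2$ one has $u_0=x_1e_2$, $p_0=0$, $\pi\nabla u_0=0$, $z_\e=p_\e$, and
\[
\|u_\e-u_0\|_{L^2(\Omega)}\ge c\e,\qquad \|p_\e\|_{L^2(\Omega)/\R}\ge c\e^{1/2}.
\]
\item[(ii)] For $h=0$, $g=0$ and a suitable smooth $F\ne0$ depending on $\e$,
\[
\|u_\e-u_0\|_{L^r(\Omega)}\ge c\,\e^{1+\frac dr-\frac{d-1}2}\|F\|_{L^q(\Omega)}\qquad(1\le r\le\infty).
\]
\end{itemize}
\end{thm}

Thus neither the rate nor the exponent $2d/(d-1)$ in \eqref{main1} can be raised, and \eqref{main2} fails for the weight $(\delta+\e)^s$ with $s<1$. Part (i) also disproves the planar bound $\|p_\e-p_0-\pi(\cdot/\e)\nabla u_0\|_{L^2/\R}\le C\e\|u_0\|_{H^2}$ stated in the 2016 preprint \cite{Xu}. The proof given there treats $\e\chi(\cdot/\e)\nabla u_0$ as $O(\e)$ in $H^{1/2}(\partial\Omega)$, whereas it is in general of order $\e^{1/2}$.

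The method depends neither on the pressure nor on the Dirichlet condition.

\begin{thm}[Elliptic systems and Neumann conditions]\label{var}
Assume \eqref{ell}, \eqref{per} and $\widehat A=\widehat A^{\,*}$.
\begin{itemize}
\item[(a)] Theorem \ref{main}, with $h$ and all pressure terms deleted, holds for the Dirichlet problem for the elliptic system $\cL_\e u_\e=F$ with $m\ge1$ components. Here $\chi$ and $\widehat A$ are the usual elliptic corrector and homogenized tensor, and $C$ depends also on $m$. For $m=1$ no symmetry is needed.
\item[(b)] For Stokes and for elliptic systems, the same estimates hold under the Neumann condition $(A(x/\e)\nabla u_\e)n-p_\e n=g$. In this case $\int_\Omega F+\int_{\partial\Omega}g=0$ is the compatibility condition, $\int_\Omega u_\e=\int_\Omega u_0=0$, and $\|g\|_{L^2(\partial\Omega)}$ replaces $\|g\|_{H^1(\partial\Omega)}$ in $\cD_r$.
\end{itemize}
\end{thm}

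For elliptic systems with $F\in L^2$ and these boundary data, the $L^2$ rate in \cite{KLS} is $\e|\ln\e|^{1/2+\sigma}$, for any $\sigma>0$, with H\"older continuous symmetric coefficients. For measurable symmetric coefficients the rate $\e|\ln\e|$ is due to \cite{Xu1}, and the loss persists in the later work \cite{WX} on random coefficients. To our knowledge these were the best rates available. It is noted in \cite[Section 1]{KLS} that the need for the logarithm was unknown even for smooth domains and $F=0$.

Section 2 collects the tools. Section 3 derives the error equation and the estimates for the homogenized problem. The $H^{1/2}$ estimate is proved in Section 4, and Theorem \ref{main} is completed in Section 5. Theorems \ref{sharp} and \ref{var} are proved in Sections 6 and 7. We use the following notation.
\begin{itemize}
\item Repeated indices are summed, $\Id$ is the identity matrix, and $\av f_E$ is the mean of $f$ over $E$. Also $Y=[0,1)^d$, $\varpi^\e(x)=\varpi(x/\e)$, and $\|f\|_{L^2/\R}=\inf_c\|f-c\|_{L^2}$. Norms with no domain indicated are over $\Omega$.
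\item $r_0=\operatorname{diam}\Omega$ and $\Sigma_t=\{x\in\Omega:\delta(x)>t\}$. The cut-off $\psi_t$ takes values in $[0,1]$, equals $1$ on $\Sigma_{2t}$, vanishes outside $\Sigma_t$, and satisfies $|\nabla\psi_t|\le C/t$.
\item $\|f\|_{H^{1/2}(E)}^2=\|f\|^2_{L^2(E)}+[f]_E^2$, where $[f]_E^2=\iint_{E\times E}|f(x)-f(y)|^2|x-y|^{-d-1}dx\,dy$. We use the embeddings $W^{1,q}(\Omega)\subset H^{1/2}(\Omega)\subset L^{q'}(\Omega)$ and the trace map $W^{1,q}(\Omega)\to L^2(\partial\Omega)$.
\item We cover $\partial\Omega$ by finitely many \emph{coordinate cylinders}. After a rigid motion each has the form $Z=\{|x'|<r,\ |x_d|<L\}$, with $\Omega\cap Z=Z\cap\{x_d>\vartheta(x')\}$. Here $\vartheta$ is Lipschitz on $\R^{d-1}$, $|\vartheta|\le L/2$, and $\delta(x)\approx x_d-\vartheta(x')$ in $\Omega\cap Z$.
\end{itemize}

\section{Preliminaries}

A weak solution of $(\mathbf{DS}_\e)$ is a pair $(u,p)\in H^1(\Omega)\times L^2(\Omega)$ with $\dv u=h$, with trace $g$, and with $\int_\Omega(A^\e\nabla u-p\Id)\cdot\nabla v=\langle F,v\rangle$ for all $v\in H^1_0(\Omega)$. The following facts are standard \cite{ADM,GM,GS}.

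\begin{lemma}\label{basic}
Assume \eqref{ell}.
\begin{itemize}
\item[(i)] If $z\in L^2(B)$ and $\nabla z=\dv f$ in a ball $B$, then $\|z-\av z_B\|_{L^2(B)}\le C(d)\|f\|_{L^2(B)}$.
\item[(ii)] $(\mathbf{DS}_\e)$ has a weak solution, unique up to a constant in $p$, and
\[
\|u\|_{H^1}+\|p\|_{L^2/\R}\le C\{\|F\|_{H^{-1}}+\|h\|_{L^2}+\|g\|_{H^{1/2}(\partial\Omega)}\}.
\]
The constant depends on $\Omega$ only through its diameter and Lipschitz character.
\item[(iii)] If $\cL_\e u+\nabla p=-\dv f$ in $2B$, where $B$ has radius $r$, then
\[
\int_B|\nabla u|^2\le C\int_{2B}\big(r^{-2}|u-\av u_{2B}|^2+|f|^2+|\dv u|^2\big).
\]
\end{itemize}
\end{lemma}

We also use Hardy's inequality: for $\tau>-1$ and $l\approx1$,
\begin{equation}\label{hardy}
\int_0^l|f|^2t^\tau dt\le C|f(l)|^2+C\int_0^l|f'|^2t^{\tau+2}dt .
\end{equation}
By Fubini's theorem, for $f\ge0$, $\tau\in\R$ and $0<\lambda\le1/2$,
\begin{equation}\label{fub}
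\int_\Omega\av f_{B(x,\lambda\delta(x))}\,\delta(x)^\tau dx\approx\int_\Omega f\,\delta^\tau .
\end{equation}

\subsection{Smoothing operators and their properties}

Fix an \emph{even} function $\zeta\in C_0^\infty(B(0,1/2))$ of integral $1$. Put $S_tV=t^{-d}\zeta(\cdot/t)*V$ and
\[
T_\e V=S_\e(\psi_{2\e}V)\in C_0^\infty(\Omega).
\]
A \emph{cell} is a cube $I=\e(z+Y)$ with $z\in\mathbb Z^d$, and $2I$ is its concentric double. We call $I$ \emph{interior} if $2I\subset\Sigma_{4\e}$, and write $\mathcal I$ for the set of interior cells. On an interior cell $T_\e V=S_\e V$, so $T_\e$ reproduces affine functions there. For every other cell, $\delta\le C\e$ on $2I\cap\Omega$. Define
\[
\overline V=\sum_{I\in\mathcal I}\av V_I\mathbf 1_I,\qquad
\|V\|_{\lay}=\|V\|_{H^{1/2}(\Omega)}+\sup_{t>0}t^{-1/2}\|V\|_{L^2(\Omega\setminus\Sigma_t)} .
\]

\begin{lemma}
Let $\varpi$ be periodic. For every cell $I$ and $1\le r<\infty$,
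\begin{equation}\label{cell1}
\|\varpi^\e T_\e V\|_{L^r(I)}+\e\|\varpi^\e\nabla T_\e V\|_{L^r(I)}\le C\|\varpi\|_{L^r(Y)}\|V\|_{L^r(2I\cap\Omega)} .
\end{equation}
If $\|\varpi\|_{L^2(Y)}\le1$, then
\begin{equation}\label{cell2}
\|V-\overline V\|_{L^2}+\|\varpi^\e(T_\e V-\overline V)\|_{L^2}+\e\|\varpi^\e\nabla T_\e V\|_{L^2}\le C\e^{1/2}\|V\|_{\lay}.
\end{equation}
\end{lemma}

\begin{proof}
On $I$ we have $|T_\e V|+\e|\nabla T_\e V|\le C\e^{-d/r}\|V\|_{L^r(2I\cap\Omega)}$. Since $\|\varpi^\e\|_{L^r(I)}=\e^{d/r}\|\varpi\|_{L^r(Y)}$, this gives \eqref{cell1}.

By \eqref{cell1}, the non-interior cells contribute at most $C\|V\|_{L^2(\Omega\setminus\Sigma_{C\e})}$ to \eqref{cell2}. On an interior cell, apply \eqref{cell1} to $V-\av V_I$ and use $\|V-\av V_I\|^2_{L^2(2I)}\le C\e[V]_{2I}^2$. The cubes $2I$ have bounded overlap, so summing the squares proves \eqref{cell2}.
\end{proof}

We also smooth at the scale $\delta(x)$. With $B_x=B(x,\delta(x)/2)$, let
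\[
\widetilde V(x)=(S_{\delta(x)/4}V)(x),\qquad \omega_V(x)=\av{|V-\av V_{B_x}|^2}_{B_x}^{1/2}.
\]

\begin{lemma}\label{whit}
The function $\widetilde V$ is locally Lipschitz in $\Omega$, and for $\tau\in\R$,
\begin{equation}\label{whit1}
\|V-\widetilde V\|_{L^2(\Omega;\delta^\tau)}+\|\nabla\widetilde V\|_{L^2(\Omega;\delta^{\tau+2})}\le C\|\omega_V\|_{L^2(\Omega;\delta^\tau)}.
\end{equation}
Moreover, $\|\omega_V\|_{L^2(\Omega;\delta^{-1})}\le C[V]_\Omega$.
\end{lemma}

\begin{proof}
The kernels of $\nabla S_t$ and $\partial_tS_t$ have mean zero, and $\delta$ is Lipschitz. Hence $\delta|\nabla\widetilde V|\le C\omega_V$. If $y\in B(x,\delta(x)/4)$, then $B(y,\delta(y)/8)\subset B_x$, so $|\widetilde V(y)-\av V_{B_x}|\le C\omega_V(x)$. Thus $\av{|V-\widetilde V|^2}_{B(x,\delta(x)/4)}\le C\omega_V(x)^2$, and \eqref{fub} gives \eqref{whit1}.

For the last claim let $f(y)=\int_\Omega|V(y)-V(z)|^2|y-z|^{-d-1}dz$. Then $\omega_V(x)^2\le C\delta(x)\av f_{B_x}$, and \eqref{fub} applies again.
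\end{proof}

\subsection{Correctors and their properties}

The correctors $\chi_k^{\beta\gamma}\in H^1_{per}(Y)$ and $\pi_k^\gamma\in L^2_{per}(Y)$ have mean zero and solve
\[
\partial_i\big(a_{ik}^{\alpha\gamma}+a_{ij}^{\alpha\beta}\partial_j\chi_k^{\beta\gamma}\big)=\partial_\alpha\pi_k^\gamma,\qquad\partial_\beta\chi_k^{\beta\gamma}=0 .
\]
They act on matrices by $(\chi\xi)^\beta=\chi_k^{\beta\gamma}\xi_k^\gamma$ and $\pi\xi=\pi_k^\gamma\xi_k^\gamma$. The homogenized tensor is $\widehat A\xi=\av{A(\xi+\nabla\chi\,\xi)}_Y$. It satisfies $\widehat A\xi\cdot\xi\ge\mu|\xi|^2$, $|\widehat A|\le C$ and $\widehat{A^*}=\widehat A^{\,*}$ \cite{GS}. The flux
\[
b_{ik}^{\alpha\gamma}=a_{ik}^{\alpha\gamma}+a_{ij}^{\alpha\beta}\partial_j\chi_k^{\beta\gamma}-\Id_i^\alpha\pi_k^\gamma-\widehat a_{ik}^{\alpha\gamma}
\]
has mean zero, and $\partial_ib_{ik}^{\alpha\gamma}=0$. Set $E_{jik}^{\alpha\gamma}=\Delta^{-1}(\partial_jb_{ik}^{\alpha\gamma}-\partial_ib_{jk}^{\alpha\gamma})$ on the torus. Then
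\begin{equation}\label{flux}
b_{ik}^{\alpha\gamma}=\partial_jE_{jik}^{\alpha\gamma},\qquad E_{jik}^{\alpha\gamma}=-E_{ijk}^{\alpha\gamma},\qquad
\|\chi\|_{H^1(Y)}+\|\pi\|_{L^2(Y)}+\|E\|_{H^1(Y)}\le C .
\end{equation}

\subsection{Non-tangential maximal functions and Cauchy integrals}

Let $\Omega_+=\Omega$ and $\Omega_-=\R^d\setminus\overline\Omega$. For $Q\in\partial\Omega$ put
\[
\Gamma_\pm(Q)=\{x\in\Omega_\pm:|x-Q|<\min(N_0\delta(x),r_0)\},\qquad (V)_\pm^*(Q)=\|V\|_{L^\infty(\Gamma_\pm(Q))}.
\]
We fix $N_0\ge2$ so large that, for $t\le r_0$, each of the two sets $\Gamma_\pm(Q)\cap B(Q,t)$ contains a ball of radius $ct$. A \emph{Carleson measure} is a measure $m$ on $\Omega$ with $m(B(Q,t))\le Ct^{d-1}$ for all $Q$ and $t$; Lebesgue measure is one. For such measures Carleson's inequality states that
\begin{equation}\label{carl}
\int_\Omega|W|^2dm\le C\|(W)_+^*\|^2_{L^2(\partial\Omega)}\qquad(W\in C(\Omega)).
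\end{equation}
For rough functions we use an averaged maximal function:
\[
\mathcal NV(Q)=\sup_{t>0}\Big(t^{-d}\int_{B(Q,t)\cap\Omega}|V|^2\Big)^{1/2},\qquad
\|V\|_{\nt}=\|V\|_{H^{1/2}(\Omega)}+\|\mathcal NV\|_{L^2(\partial\Omega)}.
\]
Directly from the definitions, $(\widetilde V)_+^*\le C\mathcal NV$.

\begin{lemma}\label{norms}
We have $\|V\|_{\lay}\le C\|V\|_{\nt}$ and $\|V\|_{\lay}\le C\|V\|_{W^{1,q}(\Omega)}$. If $V\in H^{1/2}(\R^d)$, then for either choice of sign,
\begin{equation}\label{transfer}
\|V\|_{\nt}\le C\big\{\|V\|_{H^{1/2}(\R^d)}+\|(V)_\pm^*\|_{L^2(\partial\Omega)}\big\}.
\end{equation}
\end{lemma}

\begin{proof}
If $\delta(x)\le t\le r_0$, then $B(x,2t)\cap\partial\Omega$ has surface measure at least $ct^{d-1}$. Hence
\[
\int_{\Omega\setminus\Sigma_t}|V|^2\le Ct^{1-d}\int_{\partial\Omega}\int_{B(Q,2t)\cap\Omega}|V|^2\,dx\,dS(Q)\le Ct\|\mathcal NV\|_{L^2(\partial\Omega)}^2,
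\]
which is the first claim. For the second, extend $V$ to $W^{1,q}(\R^d)$, apply the trace theorem on the graphs $x_d=\vartheta(x')+s$, and integrate over $0<s<Ct$.

For \eqref{transfer}, let $t_k=2^{-k}r_0$ with $k\ge0$, and let $o_k(Q)^2$ be the mean of $|V(x)-V(y)|^2$ over $x,y\in B(Q,t_k)$. Comparing $V$ with its mean on a ball of radius $ct_k$ inside $\Gamma_\pm(Q)\cap B(Q,t_k)$ gives
\[
\mathcal NV(Q)\le C\sup_ko_k(Q)+C(V)_\pm^*(Q).
\]
Since $B(x,t)\cap\partial\Omega$ has surface measure at most $Ct^{d-1}$,
\[
\sum_k\int_{\partial\Omega}o_k^2\,dS\le C\iint|V(x)-V(y)|^2\sum_{t_k>|x-y|/2}t_k^{-d-1}\,dx\,dy\le C[V]_{\R^d}^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{cauchy}
Let $K\in C^\infty(\R^d\setminus\{0\})$ be odd and homogeneous of degree $1-d$, and let $\cK b(x)=\int_{\partial\Omega}K(x-Q)b(Q)\,dS(Q)$. Then
\[
\|(\cK b)_\pm^*\|_{L^2(\partial\Omega)}+\|\nabla\cK b\|_{L^2(\Omega;\delta)}+\|\cK b\|_{\nt}\le C\|b\|_{L^2(\partial\Omega)}.
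\]
\end{lemma}

\begin{proof}
The bound for the first term is the Coifman--McIntosh--Meyer theorem \cite{CMM}. The bound for the second is the square function estimate for odd kernels on Lipschitz surfaces; see \cite{HMMM}. Every $V\in H^1_{loc}(\Omega)$ satisfies $\|V\|_{H^{1/2}}\le C\{\|\nabla V\|_{L^2(\Omega;\delta)}+\|V\|_{L^2}\}$, by real interpolation \cite[pp.~181--182]{JK}. With \eqref{carl}, this bounds $\cK b$ in $H^{1/2}(\Omega)$. Now apply \eqref{transfer}, with the sign $+$, to an $H^{1/2}$ extension of $\cK b|_\Omega$.
\end{proof}

\section{$O(\e^{1/2})$ convergence rate in $H_0^1(\Omega)\times L^2(\Omega)/\R$}

\subsection{The error equation}

For a matrix field $\xi\in L^2(\Omega)$ let $\varphi=T_\e\xi$, and define the \emph{residual} $R[\xi]=(f,\eta)$ by
\[
f_i^\alpha=\big[(\widehat A-A^\e)(\xi-\varphi)\big]_i^\alpha+\e\big(E_{jik}^{\alpha\gamma}-a_{ij}^{\alpha\beta}\chi_k^{\beta\gamma}\big)^\e\partial_j\varphi_k^\gamma,\qquad
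\eta=\e(\chi_k^{\beta\gamma})^\e\partial_\beta\varphi_k^\gamma .
\]
It is linear in $\xi$. For a periodic tensor $G$ with $\|G\|_{L^2(Y)}\le C$, it has the form
\begin{equation}\label{res}
R[\xi]=\big((\widehat A-A^\e)(\xi-T_\e\xi),0\big)+\e G^\e\nabla T_\e\xi .
\end{equation}
The next lemma is the usual two-scale computation, as in \cite{Gu,Xu}.

\begin{lemma}\label{erreq}
Let $(f,\eta)=R[\nabla u_0]$. Then $w_\e\in H_0^1(\Omega)$, $\dv w_\e=-\eta$, and
\begin{equation}\label{err}
\int_\Omega(A^\e\nabla w_\e-z_\e\Id)\cdot\nabla v=\int_\Omega f\cdot\nabla v\qquad(v\in H_0^1(\Omega)).
\end{equation}
Consequently,
\begin{equation}\label{energy}
\|w_\e\|_{H^1}+\|z_\e\|_{L^2/\R}+\|R[\nabla u_0]\|_{L^2}\le C\e^{1/2}\|\nabla u_0\|_{\lay}.
\end{equation}
\end{lemma}

\begin{proof}
The first two claims hold because $\varphi=T_\e\nabla u_0$ has compact support and $\chi$ is divergence free. Differentiating \eqref{wz} gives
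\begin{align*}
A^\e\nabla w_\e-z_\e\Id={}&(A^\e\nabla u_\e-p_\e\Id)-(\widehat A\nabla u_0-p_0\Id)\\
&+(\widehat A-A^\e)(\nabla u_0-\varphi)-b^\e\varphi-\e A^\e(\chi^\e\nabla\varphi).
\end{align*}
The two stresses on the first line have the same integral against $\nabla v$. By \eqref{flux},
\[
-(b^\e\varphi)_i^\alpha=\e(E_{jik}^{\alpha\gamma})^\e\partial_j\varphi_k^\gamma-\e\partial_j\big((E_{jik}^{\alpha\gamma})^\e\varphi_k^\gamma\big).
\]
The last term integrates to zero against $\partial_iv^\alpha$, by antisymmetry and compact support. This proves \eqref{err}. Then \eqref{energy} follows from \eqref{cell2} and Lemma \ref{basic}(ii).
\end{proof}

\begin{lemma}
For every interior cell $I$,
\begin{gather}
\|R[\xi]\|_{L^2(I)}\le C\min\big\{\e^{1/2}\|\nabla\xi\|_{L^q(2I)},\ \e\|\nabla\xi\|_{L^2(2I)}\big\},\label{loc1}\\
\|R[\xi]-\e G^\e\av{\nabla\xi}_I\|_{L^2(I)}\le C\e^2\|\nabla^2\xi\|_{L^2(2I)}.\label{loc2}
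\end{gather}
\end{lemma}

\begin{proof}
If $P$ is affine, then $R[P]=\e G^\e\nabla P$ on $I$. So \eqref{res} and \eqref{cell1} give
\[
\|R[\xi]-\e G^\e\nabla P\|_{L^2(I)}\le C\|\xi-P\|_{L^2(2I)}.
\]
For \eqref{loc1} take $P=\av\xi_I$ and use the Sobolev--Poincar\'e inequality, noting that $1+d/2-d/q=1/2$. For \eqref{loc2} choose $P$ with $\av P_I=\av\xi_I$ and $\nabla P=\av{\nabla\xi}_I$, and use Poincar\'e's inequality twice.
\end{proof}

\subsection{Estimates for the homogenized problem}

For $U=(\xi,p)$ with values in $\R^{d\times d}\times\R$, define the first-order operator
\[
\M(\partial)U=M_k\partial_kU=\big(-\dv(\widehat A\xi)+\nabla p,\ \ \nabla\tr\xi,\ \ (\partial_j\xi_i^\alpha-\partial_i\xi_j^\alpha)\big).
\]
Thus $\M(\partial)(\nabla u,p)=(\cL_0u+\nabla p,\nabla\dv u,0)$.

The symbol $\M(\nu)=\nu_kM_k$ is injective for $\nu\in\R^d\setminus\{0\}$. Indeed, $\M(\nu)U=0$ forces $\xi=a\otimes\nu$, $a\cdot\nu=0$ and $\widehat A(a\otimes\nu)\nu=p\nu$. Multiplying the last relation by $a$ gives $a=0$, and then $p=0$. Hence $\M^\dagger=(\M^T\M)^{-1}\M^T$ is a left inverse of $\M$. It is smooth off the origin, odd, and homogeneous of degree $-1$.

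From now on $K$ is the convolution kernel of the Fourier multiplier $-i\M^\dagger$. It satisfies the hypotheses of Lemma \ref{cauchy}, and $U=K*\M(\partial)U$ for every compactly supported distribution $U$. In particular, if $O$ is a bounded Lipschitz domain and $U\in C^1(\overline O)$, then
\begin{equation}\label{rep}
\mathbf 1_OU=K*\big(\mathbf 1_O\M(\partial)U\big)-K*\big(\M(n)U\,dS|_{\partial O}\big).
\end{equation}
Using a smooth cut-off in place of $\mathbf 1_O$, we see that solutions of $\M(\partial)U=0$ in $B(x,r)$ are smooth and satisfy
\begin{equation}\label{int}
|\nabla^kU(x)|\le C_kr^{-k}\av{|U|^2}_{B(x,r)}^{1/2}.
\end{equation}

For $\nu\neq0$, the map $(a,p)\mapsto(-\widehat A(a\otimes\nu)\nu+p\nu,\ a\cdot\nu)$ on $\R^{d+1}$ is injective, hence onto. So for compactly supported $F$ and $h$, the Fourier transform of $(F,\nabla h,0)$ at $\nu$ lies in the range of $\M(\nu)$. It follows that
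\begin{equation}\label{whole}
K*(F,\nabla h,0)=(\nabla v,s),\qquad\text{where}\quad\cL_0v+\nabla s=F,\quad\dv v=h\quad\text{in }\R^d .
\end{equation}
We normalize $v$ by $\int_\Omega v=0$.

By \cite[Theorem 1.12]{Ve} there are $C^\infty$ domains $\Omega_j\uparrow\Omega$ with uniform Lipschitz character. They are given in the coordinate cylinders of $\Omega$ by graphs $\vartheta_j$, with $\vartheta_j\to\vartheta$ uniformly and $\nabla\vartheta_j\to\nabla\vartheta$ almost everywhere.

\begin{lemma}[Rellich estimate]\label{rellich}
Assume \eqref{sym} and let $O=\Omega_j$. Let $(u,p)\in C^\infty(\overline O)$ solve $\cL_0u+\nabla p=0$, $\dv u=0$, and put $U=(\nabla u,p)$. Then, with $C$ independent of $j$,
\[
\|U\|_{L^2(\partial O)}\le C\big\{\|\nabla_{\tan}u\|_{L^2(\partial O)}+\|U\|_{L^2(O)}\big\}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to symmetric $\widehat A$.} Let $d=2$ and $A_a=(\widehat A-\widehat A^{\,*})/2$. After symmetrization in $i,j$, the tensor $A_a$ is antisymmetric in $\alpha,\beta$. Hence $\dv(A_a\nabla u)=c_{ij}\partial_i\partial_ju^\perp$, where $u^\perp=(-u^2,u^1)$ and the $c_{ij}$ are constants. Since $\dv u=0$, the field $u^\perp$ is curl free. Therefore $\dv(A_a\nabla u)=\nabla s$ with $s=c_{ij}\partial_i(u^\perp)^j$. So $(u,p-s)$ solves the system for the symmetric part of $\widehat A$, and $|s|\le C|\nabla u|$. We may thus assume $\widehat A=\widehat A^{\,*}$.

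\emph{Step 2: the gradient.} Write $\Lambda=\|U\|_{L^2(O)}$ and $\|\cdot\|_\partial=\|\cdot\|_{L^2(\partial O)}$. Rotations preserve symmetry and ellipticity, so we may work in a coordinate cylinder $Z$. There $-n_d\ge c>0$ on $\partial O$. For a smooth pair $(v,s)$ with stress $\Xi=\widehat A\nabla v-s\Id$, symmetry gives
\[
\partial_d(\widehat A\nabla v\cdot\nabla v)-2\partial_i(\Xi_i^\alpha\partial_dv^\alpha)=2(\cL_0v+\nabla s)\cdot\partial_dv+2s\,\partial_d\dv v .
\]
If $\partial_d\dv v=0$ and $\Theta\in C_0^\infty(Z)$, integration against $\Theta^2$ yields
\begin{equation}\label{rel}
\Big|\int_{\partial O}\Theta^2\big(n_d\widehat A\nabla v\cdot\nabla v-2\,\Xi n\cdot\partial_dv\big)\Big|
\le C\int_{O\cap Z}\big(|\nabla v|^2+s^2+|\cL_0v+\nabla s|^2\big).
\end{equation}
Take $(v,s)=(u,p)$ and let $a=\partial u/\partial n$. Up to errors bounded by $C|\nabla_{\tan}u|$, we have $\nabla u=a\otimes n$, $\partial_du=n_da$ and $a\cdot n=\dv u=0$. Therefore
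\[
|\Xi n\cdot\partial_du-n_d\widehat A\nabla u\cdot\nabla u|\le C|\nabla_{\tan}u||U|.
\]
Inserting this in \eqref{rel} and summing over the cylinders, we get
\begin{equation}\label{rel1}
\|\nabla u\|_\partial^2\le C\|\nabla_{\tan}u\|_\partial\|U\|_\partial+C\Lambda^2 .
\end{equation}

\emph{Step 3: the pressure.} In $\overline O\cap Z$ define the primitives
\[
(u^\sharp,p^\sharp)(x)=\int_L^{x_d}(u,p)(x',t)\,dt .
\]
The functions $F^\sharp=\cL_0u^\sharp+\nabla p^\sharp$ and $\dv u^\sharp$ have zero $x_d$-derivative. On the top $\{x_d=L\}$, each entry of $\nabla^2u^\sharp$ and $\nabla p^\sharp$ is either zero or an entry of $U$. The top is at distance at least $c$ from $\partial O$. So \eqref{int} gives $|F^\sharp|+|\nabla F^\sharp|\le C\Lambda$ throughout $O\cap Z$, and hence
\begin{equation}\label{point}
|\nabla p^\sharp|\le C|\nabla^2u^\sharp|+C\Lambda .
\end{equation}
Since $\partial_d\nabla^2u^\sharp=\nabla^2u$, we obtain from \eqref{hardy}, \eqref{int} and \eqref{fub} that
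\[
\int_{O\cap Z}|\nabla^2u^\sharp|^2\le C\Lambda^2+C\int_O\operatorname{dist}(x,\partial O)^2|\nabla^2u|^2\le C\Lambda^2 .
\]
Now apply \eqref{rel} to $(v,s)=(\partial_ku^\sharp,\partial_kp^\sharp)$, for which $\partial_dv=\partial_ku$. Summing over $k$ and using \eqref{point},
\[
\int_{\partial O}\Theta^2|\nabla^2u^\sharp|^2\le C\int_{\partial O}\Theta^2\big(|\nabla^2u^\sharp|+\Lambda\big)|\nabla u|+C\Lambda^2 .
\]
Thus $\|\Theta\nabla^2u^\sharp\|_\partial\le C\|\nabla u\|_\partial+C\Lambda$. Since $p=\partial_dp^\sharp$, \eqref{point} and a sum over the cylinders give
\begin{equation}\label{rel2}
\|p\|_\partial\le C\|\nabla u\|_\partial+C\Lambda .
\end{equation}
The lemma follows from \eqref{rel1}, \eqref{rel2} and Young's inequality.
\end{proof}

\begin{lemma}\label{reg}
Assume \eqref{sym}. Let $(u,p)$ solve $(\mathbf{DS}_0)$ with $F=0$, $h=0$, $g\in H^1(\partial\Omega)$ and $\int_\Omega p=0$. Then $U=(\nabla u,p)$ satisfies
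\[
\|U\|_{\nt}+\|\nabla U\|_{L^2(\Omega;\delta)}+\|\nabla^2U\|_{L^2(\Omega;\delta^3)}\le C\|g\|_{H^1(\partial\Omega)}.
\]
\end{lemma}

\begin{proof}
The third term is bounded by the second, by \eqref{int} and \eqref{fub}. Restrictions of $C^\infty(\R^d)$ fields are dense in $H^1(\partial\Omega)$, and subtracting a multiple of $x$ restores the zero flux condition. By Lemma \ref{basic}(ii) and Fatou's lemma, we may therefore assume $g\in C^\infty(\R^d)$.

Let $g_j=g-c_jx$, where $c_j=d^{-1}\av{\dv g}_{\Omega_j}\to0$. Then $\|g_j\|_{H^1(\partial\Omega_j)}\to\|g\|_{H^1(\partial\Omega)}$. Let $(u_j,p_j)$ solve the homogeneous system in $\Omega_j$ with boundary value $g_j$ and $\int_{\Omega_j}p_j=0$. It is smooth up to the boundary \cite{GM}. By Lemmas \ref{basic}(ii) and \ref{rellich}, $U_j=(\nabla u_j,p_j)$ satisfies
\[
\|U_j\|_{L^2(\Omega_j)}+\|U_j\|_{L^2(\partial\Omega_j)}\le C\|g_j\|_{H^1(\partial\Omega_j)}.
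\]
Extended by zero, the pairs $(u_j-g_j,p_j)$ are bounded in $H_0^1(\Omega)\times L^2(\Omega)$. By uniqueness they converge weakly to $(u-g,p)$. By \eqref{int}, $U_j\to U$ pointwise in $\Omega$.

Formula \eqref{rep} gives $U_j=K*m_j$ in $\Omega_j$, with $m_j=-\M(n)U_j\,dS|_{\partial\Omega_j}$. A subsequence of these measures converges weakly-$*$ to a measure $m$. For continuous $\Theta$,
\[
\Big|\int\Theta\,dm\Big|\le C\|g\|_{H^1(\partial\Omega)}\lim_j\|\Theta\|_{L^2(\partial\Omega_j)}=C\|g\|_{H^1(\partial\Omega)}\|\Theta\|_{L^2(\partial\Omega)}.
\]
Hence $m=b\,dS|_{\partial\Omega}$ with $\|b\|_{L^2(\partial\Omega)}\le C\|g\|_{H^1(\partial\Omega)}$, and $U=\cK b$ in $\Omega$. Lemma \ref{cauchy} finishes the proof.
\end{proof}

\begin{thm}\label{half}
Assume \eqref{ell}--\eqref{sym}, and let $r\in\{q,2\}$. After adding a constant to $p_0$, we can write $(\nabla u_0,p_0)=U_1+U_2$, where $\M(\partial)U_2=0$ in $\Omega$ and
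\begin{equation}\label{split}
\|U_1\|_{W^{1,r}}+\|U_2\|_{\nt}+\|\nabla U_2\|_{L^2(\Omega;\delta)}+\|\nabla^2U_2\|_{L^2(\Omega;\delta^3)}\le C\cD_r .
\end{equation}
In particular $\|\nabla u_0\|_{\lay}\le C\cD_q$, and
\begin{equation}\label{rate0}
\|w_\e\|_{H^1}+\|z_\e\|_{L^2/\R}+\|R[\nabla u_0]\|_{L^2}\le C\e^{1/2}\cD_q .
\end{equation}
\end{thm}

\begin{proof}
We split the solution as in \cite{Sh2,Xu}. Extend $F$ by zero, and extend $h$ to a $W^{1,r}$ function supported in a fixed ball. Let $U_1=(\nabla v,s)$ be given by \eqref{whole}. The Calder\'on--Zygmund and Young inequalities give $\|U_1\|_{W^{1,r}(\Omega)}\le C\cD_r$. By the trace theorem, $\|v\|_{H^1(\partial\Omega)}\le C\cD_r$. Lemma \ref{reg}, applied to $(u_0-v,p_0-s)$, proves \eqref{split}. The remaining claims follow from Lemma \ref{norms} and \eqref{energy}.
\end{proof}

\section{$O(\e)$ convergence rate in $H^{1/2}(\Omega)$}

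We assume \eqref{ell}--\eqref{sym} throughout this section. These conditions also hold for $A^*$, whose correctors we denote by $(\chi^*,\pi^*)$. For $\Phi\in C_0^\infty(\Omega;\R^d)$, let $(\phi_\e,\theta_\e)$ solve the adjoint problem
\[
\cL_\e^*\phi_\e+\nabla\theta_\e=\Phi,\quad\dv\phi_\e=0\quad\text{in }\Omega,\qquad\phi_\e=0\quad\text{on }\partial\Omega,
\]
and let $(\phi_0,\theta_0)$ solve its homogenized version. We write
\[
V=(\nabla\phi_0,\theta_0),\qquad\|\Phi\|_*=\sup\Big\{\int_\Omega\Phi\cdot v:\ \|v\|_{H^{1/2}(\Omega)}\le1\Big\}.
\]
Define a periodic linear map $\Pi$ on $\R^{d\times d}\times\R$ and a constant bilinear form $\mathfrak c$ by
\[
\Pi(y)(\xi,s)=\big(\xi+\nabla\chi^*(y)\xi,\ s+\pi^*(y)\xi\big),\qquad
\mathfrak c(X,W)=\int_YG(y)X\cdot\Pi(y)W\,dy .
\]
Since $G$ and $\Pi$ are bounded in $L^2(Y)$, we have $|\mathfrak c|\le C$. Let $\nabla u_0=\xi_1+\xi_2$, where $\xi_1,\xi_2$ are the matrix parts of $U_1,U_2$ in Theorem \ref{half} with $r=q$.

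\begin{lemma}[Duality lemma]\label{dual}
For any choice of the additive constant in $\theta_0$,
\[
\Big|\int_\Omega w_\e\cdot\Phi-\e\int_\Omega\mathfrak c(\nabla\xi_2,\overline V)\Big|\le C\e\,\cD_q\|V\|_{\lay}.
\]
\end{lemma}

\begin{proof}
Test the adjoint equation with $w_\e$, and \eqref{err} with $\phi_\e$. For any choice of the constant in $\theta_\e$, this gives
\[
\int_\Omega w_\e\cdot\Phi=\int_\Omega R[\nabla u_0]\cdot(\nabla\phi_\e,\theta_\e).
\]
Let $(w_\e^*,z_\e^*)$ be the errors \eqref{wz} for the adjoint problem, and fix that constant by $\int_\Omega z_\e^*=0$. Then
\begin{align*}
(\nabla\phi_\e,\theta_\e)-\Pi^\e\overline V={}&(\nabla w_\e^*,z_\e^*)+(V-\overline V)\\
&+(\Pi^\e-\mathrm{Id})(T_\e V-\overline V)+\big(\e(\chi^*)^\e\nabla T_\e\nabla\phi_0,\,0\big).
\end{align*}
By \eqref{energy} and \eqref{cell2}, this has $L^2$ norm at most $C\e^{1/2}\|V\|_{\lay}$. Combining this with \eqref{rate0}, we find
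\begin{equation}\label{d1}
\Big|\int_\Omega w_\e\cdot\Phi-\sum_{I\in\mathcal I}\int_I\big(R[\xi_1]+R[\xi_2]\big)\cdot\Pi^\e\av V_I\Big|\le C\e\,\cD_q\|V\|_{\lay}.
\end{equation}
On each interior cell,
\[
\|\Pi^\e\av V_I\|_{L^2(I)}\le C\|V\|_{L^2(I)}\le C\e^{1/2}\|V\|_{L^{q'}(I)}.
\]
By \eqref{loc1} and H\"older's inequality, the terms of \eqref{d1} containing $\xi_1$ are therefore bounded by
\[
C\e\sum_{I\in\mathcal I}\|\nabla\xi_1\|_{L^q(2I)}\|V\|_{L^{q'}(I)}\le C\e\|\nabla\xi_1\|_{L^q}\|V\|_{L^{q'}}\le C\e\,\cD_q\|V\|_{\lay}.
\]

In the other terms we replace $R[\xi_2]$ by $\e G^\e\av{\nabla\xi_2}_I$. The function $\delta$ is comparable to a constant on each $2I$. So by \eqref{loc2} the total error is at most
\[
C\e^2\|\nabla^2\xi_2\|_{L^2(\Omega;\delta^3)}\|V\|_{L^2(\Sigma_\e;\delta^{-3})}.
\]
Splitting $\Sigma_\e$ into the layers $2^k\e<\delta\le2^{k+1}\e$ gives
\[
\|V\|^2_{L^2(\Sigma_\e;\delta^{-3})}\le C\sum_{k\ge0}(2^k\e)^{-2}\|V\|_{\lay}^2\le C\e^{-2}\|V\|_{\lay}^2.
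\]
By \eqref{split}, the error is again at most $C\e\cD_q\|V\|_{\lay}$. Finally, each $I$ is a full period, so
\[
\sum_{I\in\mathcal I}\int_IG^\e\av{\nabla\xi_2}_I\cdot\Pi^\e\av V_I
=\sum_{I\in\mathcal I}|I|\,\mathfrak c\big(\av{\nabla\xi_2}_I,\av V_I\big)=\int_\Omega\mathfrak c(\nabla\xi_2,\overline V).\qedhere
\]
\end{proof}

The Cauchy--Schwarz inequality bounds the last integral by $C\|\nabla\xi_2\|_{L^2(\Omega;\delta)}\|V\|_{L^2(\Sigma_\e;\delta^{-1})}$, and the second factor is typically of size $|\ln\e|^{1/2}$. The next lemma avoids this loss.

\begin{lemma}[Bilinear estimate]\label{bil}
Let $\M(\partial)U=0$ in $\Omega$, and let $W$ be a scalar Lipschitz function with compact support in $\Omega$. Then for each $j$,
\[
\Big|\int_\Omega W\,\partial_jU\Big|\le C\|\nabla U\|_{L^2(\Omega;\delta)}\big\{\|\nabla W\|_{L^2(\Omega;\delta)}+\|(W)_+^*\|_{L^2(\partial\Omega)}\big\}.
\]
\end{lemma}

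\begin{proof}
By \eqref{carl}, $\|W\|_{L^2}\le C\|(W)_+^*\|_{L^2(\partial\Omega)}$. So multiplying $W$ by a fixed smooth function increases the right-hand side by at most a constant factor. Where $\delta\ge c$, the estimate follows from Cauchy--Schwarz. Using a partition of unity, we may thus assume that $W$ is supported in $\Omega\cap Z$ for a coordinate cylinder $Z$.

We use the adapted distance of Dahlberg, Kenig and Stein \cite{Da,DKPV}. It is a function $\rho\in C^\infty(\Omega\cap Z)$ such that
\begin{equation}\label{rho}
\rho\approx\delta,\qquad|\nabla\rho|\approx1,\qquad\mathbf 1_{\Omega\cap Z}\,|\nabla^2\rho|^2\delta\,dx\ \text{ is a Carleson measure}.
\end{equation}
(One defines $\rho(x)$ as the solution $t$ of $x_d=Nt+\vartheta^{(t)}(x')$, where $\vartheta^{(t)}$ is $\vartheta$ mollified at scale $t$ and $N$ is large.) Since $M_k\partial_kU=0$,
\[
M_k(\partial_k\rho\,\partial_jU-\partial_j\rho\,\partial_kU)=\M(\nabla\rho)\partial_jU .
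\]
Multiply on the left by $W\M^\dagger(\nabla\rho)$, and put $W_k=W\M^\dagger(\nabla\rho)M_k$. Integrating by parts to remove the derivatives from $\rho$, we obtain
\[
\int_\Omega W\partial_jU=\int_\Omega W_k(\partial_k\rho\,\partial_jU-\partial_j\rho\,\partial_kU)
=-\int_\Omega\rho\,(\partial_kW_k\,\partial_jU-\partial_jW_k\,\partial_kU),
\]
because the second derivatives of $U$ cancel. Now $|\nabla W_k|\le C(|\nabla W|+|W||\nabla^2\rho|)$. The lemma follows from Cauchy--Schwarz, \eqref{rho} and \eqref{carl}.
\end{proof}

\begin{lemma}[Adjoint estimate]\label{adj}
For a suitable choice of the constant in $\theta_0$, we have $\|V\|_{\nt}\le C\|\Phi\|_*$.
\end{lemma}

\begin{proof}
In this proof $\M$ and $K$ are built from $\widehat A^{\,*}$. Let $V_1=K*(\Phi,0,0)=(\nabla v,s)$, as in \eqref{whole}. It is smooth on $\R^d$.

Let $\cK'$ be the Cauchy integral with kernel $K(-x)^T$. By Fubini's theorem and Lemma \ref{cauchy}, for $b\in L^2(\partial\Omega)$,
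\[
\Big|\int_{\partial\Omega}V_1\cdot b\Big|=\Big|\int_\Omega(\Phi,0,0)\cdot\cK'b\Big|\le\|\Phi\|_*\|\cK'b\|_{H^{1/2}(\Omega)}\le C\|\Phi\|_*\|b\|_{L^2(\partial\Omega)}.
\]
Hence $\|V_1\|_{L^2(\partial\Omega)}\le C\|\Phi\|_*$. Since $\Phi$ is supported in $\Omega$, formula \eqref{rep} with $O=\Omega$ shows that $V_1=\cK(\M(n)V_1)$ in the exterior $\Omega_-$. By Lemma \ref{cauchy},
\[
\|(V_1)_-^*\|_{L^2(\partial\Omega)}\le C\|\Phi\|_* .
\]

We now carry this bound across the boundary. Let $\Theta\in C_0^\infty(\R^d)$ equal $1$ on $B(0,3r_0)$. The function $V_1'=(\Theta K)*(\Phi,0,0)$ agrees with $V_1$ on $\Omega$ and on every $\Gamma_-(Q)$. The Fourier transform of $\Theta K$ is bounded by $C(1+|\nu|)^{-1}$, so
\[
\|V_1'\|_{H^{1/2}(\R^d)}\le C\|\Phi\|_{H^{-1/2}(\R^d)}\le C\|\Phi\|_* .
\]
Thus \eqref{transfer}, with the sign $-$, gives $\|V_1\|_{\nt}\le C\|\Phi\|_*$.

Finally, $(\phi_0-v,\theta_0-s)$ solves the homogeneous system with boundary value $-v$, and
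\[
\|v\|_{H^1(\partial\Omega)}\le C\{\|V_1\|_{L^2(\partial\Omega)}+\|V_1\|_{L^2(\Omega)}\}\le C\|\Phi\|_* .
\]
Normalize $\int_\Omega(\theta_0-s)=0$. Then Lemma \ref{reg} gives $\|V-V_1\|_{\nt}\le C\|\Phi\|_*$.
\end{proof}

\begin{thm}\label{hhalf}
Under \eqref{ell}--\eqref{sym}, we have $\|w_\e\|_{H^{1/2}(\Omega)}\le C\e\,\cD_q$.
\end{thm}

\begin{proof}
Normalize $\theta_0$ as in Lemma \ref{adj}, and let $W=\psi_\e\widetilde V$. By Lemma \ref{whit},
\[
\|V-\widetilde V\|_{L^2(\Omega;\delta^{-1})}+\|\nabla\widetilde V\|_{L^2(\Omega;\delta)}\le C\|V\|_{\nt}.
\]
Together with Lemma \ref{norms}, this gives $\|\widetilde V\|_{L^2(\Omega\setminus\Sigma_{2\e})}\le C\e^{1/2}\|V\|_{\nt}$, which controls the term $\widetilde V\nabla\psi_\e$ in $\nabla W$. Since also $(W)_+^*\le C\mathcal NV$, we obtain
\[
\|\nabla W\|_{L^2(\Omega;\delta)}+\|(W)_+^*\|_{L^2(\partial\Omega)}\le C\|V\|_{\nt}.
\]
The function $\overline V-\psi_\e V=(\overline V-V)+(1-\psi_\e)V$ vanishes outside $\Sigma_\e$. So by \eqref{cell2},
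\[
\|\overline V-W\|_{L^2(\Omega;\delta^{-1})}\le\e^{-1/2}\|\overline V-\psi_\e V\|_{L^2}+\|V-\widetilde V\|_{L^2(\Omega;\delta^{-1})}\le C\|V\|_{\nt}.
\]
Apply Lemma \ref{bil} to $U_2$ and the components of $W$, and use Cauchy--Schwarz for $\overline V-W$. This yields
\[
\Big|\int_\Omega\mathfrak c(\nabla\xi_2,\overline V)\Big|\le C\|\nabla U_2\|_{L^2(\Omega;\delta)}\|V\|_{\nt}\le C\cD_q\|V\|_{\nt}.
\]
Lemmas \ref{dual} and \ref{adj} now give $|\int_\Omega w_\e\cdot\Phi|\le C\e\cD_q\|\Phi\|_*$ for every $\Phi\in C_0^\infty(\Omega)$. Test functions separate the points of the Hilbert space $H^{1/2}(\Omega)$, so they are dense in its dual. The theorem follows.
\end{proof}

\section{$O(\e)$ weighted convergence rates for the gradient and the pressure}

\begin{lemma}\label{wt}
Assume \eqref{ell}. Let $(w,z)\in H^1(\Omega)\times L^2(\Omega)$ solve $\cL_\e w+\nabla z=-\dv f$ in $\Omega$. Then
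\[
\|\nabla w\|_{L^2(\Omega;\delta)}+\inf_c\|z-c\|_{L^2(\Omega;\delta)}
\le C\big\{[w]_\Omega+\|f\|_{L^2(\Omega;\delta)}+\|\dv w\|_{L^2(\Omega;\delta)}\big\}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(iii),
\[
\av{|\nabla w|^2}_{B(x,\delta(x)/4)}\le C\delta(x)^{-2}\omega_w(x)^2+C\av{|f|^2+|\dv w|^2}_{B_x}.
\]
Multiply by $\delta(x)$ and integrate. Then \eqref{fub} and Lemma \ref{whit} give the bound for $\nabla w$.

Since $\nabla z=\dv(A^\e\nabla w-f)$, Lemma \ref{basic}(i) gives $\omega_z(x)^2\le C\av{|\nabla w|^2+|f|^2}_{B_x}$. By \eqref{whit1} and \eqref{fub},
\[
\|z-\widetilde z\|_{L^2(\Omega;\delta)}+\|\nabla\widetilde z\|_{L^2(\Omega;\delta^3)}\le C\big\{\|\nabla w\|_{L^2(\Omega;\delta)}+\|f\|_{L^2(\Omega;\delta)}\big\}.
\]
In each coordinate cylinder, multiply $\widetilde z-c$ by a cut-off in $x_d$ that equals $1$ for $x_d\le2L/3$ and vanishes at $x_d=L$. Applying \eqref{hardy} with $\tau=1$ on vertical segments gives
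\[
\|\widetilde z-c\|_{L^2(\Omega;\delta)}\le C\|\nabla\widetilde z\|_{L^2(\Omega;\delta^3)}+C\|\widetilde z-c\|_{L^2(\Omega')},
\]
for a fixed smooth connected domain $\Omega'\Subset\Omega$. Take $c=\av{\widetilde z}_{\Omega'}$ and use Poincar\'e's inequality on $\Omega'$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Since $\chi\in H^1(Y)\subset L^{q'}(Y)$, estimate \eqref{cell1} and Theorem \ref{half} give
\[
\|\chi^\e T_\e\nabla u_0\|_{L^{q'}}\le C\|\nabla u_0\|_{L^{q'}}\le C\cD_q .
\]
So \eqref{main1} follows from Theorem \ref{hhalf} and the embedding $H^{1/2}\subset L^{q'}$.

Now let $\cD_2<\infty$. Then $\|\nabla^2u_0\|_{L^2(\Omega;\delta)}\le C\cD_2$, by \eqref{split} with $r=2$. Use \eqref{loc1} on the interior cells, and \eqref{rate0} on the rest of $\Omega$, where $\delta\le C\e$. This gives
\[
\|R[\nabla u_0]\|_{L^2(\Omega;\delta)}\le C\e\|\nabla^2u_0\|_{L^2(\Omega;\delta)}+C\e^{1/2}\|R[\nabla u_0]\|_{L^2}\le C\e\,\cD_2 .
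\]
By Lemma \ref{erreq}, Lemma \ref{wt} and Theorem \ref{hhalf}, there is a constant $c$ with
\[
\|\nabla w_\e\|_{L^2(\Omega;\delta)}+\|z_\e-c\|_{L^2(\Omega;\delta)}\le C\e\,\cD_2 .
\]
By \eqref{rate0}, there is a constant $c'$ with $\|\nabla w_\e\|_{L^2}+\|z_\e-c'\|_{L^2}\le C\e^{1/2}\cD_2$. Comparing the two bounds shows that $|c-c'|\le C\e^{1/2}\cD_2$, so we may take $c'=c$. This proves \eqref{main2}.
\end{proof}

\section{Sharpness}

\begin{proof}[\textbf{Proof of Theorem \ref{sharp}}]
(i) Let $a(t)=2+\sin2\pi t$. Let $\kappa$ be the periodic function of mean zero with $(a(1+\kappa'))'=0$. It is smooth and not identically zero. The corrector associated with the matrix $\nabla(x_1e_2)$ is $\kappa(y_1)e_2$, with zero pressure. Hence $u_0=x_1e_2$, $p_0=0$, $\pi\nabla u_0=0$ and $z_\e=p_\e$.

Write $\kappa^\e=\kappa(x_1/\e)$ and $v=(u_\e-u_0)\cdot e_2\in H_0^1(\Omega)$. Then
\[
v-\e\kappa^\e=w_\e\cdot e_2-\e\kappa^\e(1-S_\e\psi_{2\e}),
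\]
so \eqref{rate0} gives $\|\nabla(v-\e\kappa^\e)\|_{L^2}\le C\e^{1/2}$. Let $O_t=\Omega\cap\{x_2<t\}$, where $0<t\le1$. The primitive $\e\int_0^{x_1/\e}\kappa$ of $\kappa^\e$ is $O(\e)$, and it vanishes at $x_1=0$ and $x_1=1$. Integrating by parts in $x_1$,
\[
\int_{O_t}v\,\kappa^\e=\e\int_{O_t}|\kappa^\e|^2+\int_{O_t}(v-\e\kappa^\e)\kappa^\e\ge c\e t-C\e^{3/2}t^{1/2}.
\]
By Cauchy--Schwarz,
\begin{equation}\label{low}
\|v\|_{L^2(O_t)}\ge c\e t^{1/2}-C\e^{3/2}.
\end{equation}
The choice $t=1$ gives the lower bound for the velocity.

Next take $t=N\e$ in \eqref{low}, with $N$ large and fixed. Since $v=0$ on $\{x_2=0\}$, we have $\|v\|_{L^2(O_t)}\le t\|\partial_2v\|_{L^2}$. Hence $\|\partial_2v\|_{L^2}\ge c\e^{1/2}$. For $\alpha\ne2$, the component $u_\e^\alpha$ lies in $H_0^1(\Omega)$ and solves $\dv(a(x_1/\e)\nabla u_\e^\alpha)=\partial_\alpha p_\e$. Thus $\|\nabla u_\e^\alpha\|_{L^2}\le\|p_\e\|_{L^2/\R}$. Incompressibility gives $\partial_2v=-\sum_{\alpha\ne2}\partial_\alpha u_\e^\alpha$, and the lower bound for the pressure follows.

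(ii) The corrector minimizes the cell energy, so $\widehat A\xi\cdot\xi\le\av{A\xi\cdot\xi}_Y=2|\xi|^2$. Choose a nonzero divergence-free field $v\in C_0^\infty((0,1/2)^d;\R^d)$. On its support $a(y_1)>2$. Put $u_0=\e v(\cdot/\e)$, $p_0=0$ and $F=\cL_0u_0$. Testing both systems with $u_0$ gives
\[
\int_\Omega(u_0-u_\e)\cdot\cL_\e u_0=\int_\Omega(A^\e-\widehat A)\nabla u_0\cdot\nabla u_0\ge c\e^d .
\]
By scaling, $\|\cL_\e u_0\|_{L^{r'}}\le C\e^{d-1-d/r}$, where $r'$ is conjugate to $r$. H\"older's inequality then gives $\|u_\e-u_0\|_{L^r}\ge c\e^{1+d/r}$. Since $\|F\|_{L^q}=C\e^{(d-1)/2}$, this proves (ii).
\end{proof}

\section{Elliptic systems and Neumann conditions}

\begin{proof}[\textbf{Proof of Theorem \ref{var}}]
(a) Delete the pressures, $\pi$, $h$ and $\eta$ throughout. Take $U=\xi$ with values in $\R^{m\times d}$, and
\[
\M(\partial)\xi=\big(-\dv(\widehat A\xi),\ (\partial_j\xi_i^\alpha-\partial_i\xi_j^\alpha)\big).
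\]
By ellipticity the symbol is injective, and its range contains every vector of the form $(F,0)$. So \eqref{rep}--\eqref{whole} hold. Lemma \ref{rellich} follows from its Step 2 alone, where the constraint $\dv u=0$ served only to handle the pressure terms. All other proofs in Sections 2--5 are unchanged. Symmetry is used only in Lemma \ref{rellich}. For $m=1$ it is not needed there, because $\cL_0$ depends only on the symmetric part of $\widehat A$.

(b) We treat the Stokes system; the elliptic case follows by the deletions in (a). Test functions now range over $H^1(\Omega)$. The divergence maps $H^1(\Omega)$ onto $L^2(\Omega)$. So the energy estimate of Lemma \ref{basic}(ii) holds with $\|p\|_{L^2}$ on the left, and with the force and the boundary datum measured in the dual of $H^1(\Omega)$. There are no free constants in the pressures, and none has to be chosen. The boundary condition enters in four further places.

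First, \eqref{err} holds for all $v\in H^1(\Omega)$. Indeed, the two problems have the same data, and $T_\e\nabla u_0$ has compact support. Also $|\int_\Omega w_\e|\le C\e\|\nabla u_0\|_{L^2}$ by \eqref{cell1}. Hence \eqref{energy} holds, with $\|z_\e\|_{L^2}$ in place of the quotient norm.

Second, let $\Xi=\widehat A\nabla u-p\Id$ in Lemma \ref{rellich}. Then \eqref{rel} gives directly $\|\nabla u\|_\partial\le C\|\Xi n\|_\partial+C\Lambda$. Estimate \eqref{rel2} involves no boundary condition. Thus $\|U\|_\partial\le C\|\Xi n\|_\partial+C\Lambda$. In Lemma \ref{reg}, reduce to $g\in C^\infty(\R^d)$ with $\int_{\partial\Omega}g=0$, and solve the Neumann problem in $\Omega_j$ with datum $g-\av g_{\partial\Omega_j}$. The solutions are smooth up to the boundary \cite{GM}, and $\mathbf 1_{\Omega_j}U_j$ is bounded in $L^2(\Omega)$. Passing to the limit against test functions in $C^\infty(\R^d)$ identifies the weak limit as $U$. The rest of that proof gives Lemma \ref{reg} with $\|g\|_{L^2(\partial\Omega)}$ on the right.

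Third, Theorem \ref{half} and Lemma \ref{adj} subtract a whole-space solution $(v,s)$. Its Neumann datum is bounded by $C\|(\nabla v,s)\|_{L^2(\partial\Omega)}$, and both proofs control this quantity.

Fourth, the adjoint Neumann problem requires $\int_\Omega\Phi=0$. For such $\Phi$, Section 4 gives $|\int_\Omega w_\e\cdot\Phi|\le C\e\cD_q\|\Phi\|_*$. Fix $\Theta\in C_0^\infty(\Omega)$ of integral $1$. For a general $\Phi$, apply this bound to $\Phi-\Theta\int_\Omega\Phi$, whose norm is at most $C\|\Phi\|_*$. We obtain
\[
\Big\|w_\e-\int_\Omega\Theta w_\e\Big\|_{H^{1/2}}\le C\e\,\cD_q .
\]
Since $|\int_\Omega w_\e|\le C\e\cD_q$, Theorem \ref{hhalf} follows. Section 5 uses no boundary condition.
\end{proof}

\end{document}
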